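\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Strong openness on subanalytic sets]{Boundary points, real integrals and strong openness on subanalytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32U05 32B20 32U25 32A36 14B05}
\keywords{strong openness, Jonsson-Musta\c{t}\u{a}'s conjecture, boundary point, subanalytic set, real integrability exponent}

\begin{abstract}
The strong openness theorem and the Jonsson-Musta\c{t}\u{a} volume estimate concern integrals over a full neighborhood of a point of $\C^n$. We prove that both hold for integrals over an arbitrary bounded subanalytic subset of $\C^n$, of any real dimension and with any subanalytic density. This includes domains with real analytic boundary at their boundary points, real analytic hypersurfaces, and $\R^n\subset\C^n$. In this generality the semicontinuity of exponents and the effectiveness results of the $L^2$ theory are false. We show instead that the critical exponent is always realized by a family of monomial boxes in a real analytic chart. Analyticity cannot be replaced by smoothness, even for convex domains.
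\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Backgrounds and motivations}
\

Let $\psi$ be plurisubharmonic (psh) and let $F$ be holomorphic near $o\in\C^n$. The strong openness property says that if $|F|^2e^{-\psi}$ is integrable near $o$, then so is $|F|^2e^{-(1+\eps)\psi}$ for some $\eps>0$. It was conjectured by Demailly and proved by Guan-Zhou \cite{GZSOC}. The case $F\equiv1$, conjectured in \cite{DK01}, is due to Berndtsson \cite{Bern13}. Dimension two had been settled in \cite{FJ05,JM12}.

Jonsson-Musta\c{t}\u{a} \cite{JM13} proposed a quantitative form. If $c$ is the supremum of the exponents for which $|F|^2e^{-2c\psi}$ is integrable near $o$, and $c<+\infty$, then
\begin{equation}\label{eq:JM}
\text{the volume of }\{c\psi-\log|F|<\log r\}\text{ is at least a constant times }r^2.
\end{equation}
Guan-Zhou \cite{GZeff} deduced \eqref{eq:JM} from strong openness. Bao-Guan-Yuan \cite{BGY} gave a direct proof with a sharp constant, by extending Guan's concavity of minimal $L^2$ integrals \cite{G16} to boundary points of the sets $\{\psi-2\log|F|<-t\}$. They also obtained strong openness for modules at these boundary points.

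The boundary points in \cite{BGY} are special: multiplication by a power of $F$ relates the modules to multiplier ideals on a full neighborhood of $o$. There is no such relation at an ordinary boundary point of a domain. This leads to the following question.

\begin{Question}\label{Q}
Do strong openness and \eqref{eq:JM} hold when one integrates only over one side of a real analytic hypersurface, over the hypersurface itself, or over $\R^n\subset\C^n$?
\end{Question}

There are reasons to doubt it. In the complex case the exponent is semicontinuous \cite{DK01}, and $\eps$ can be bounded below in terms of the size of the integral \cite{GZeff,G16} (see also \cite{Tak}). The instability of real integrals has been known since Varchenko \cite{Var} (see also \cite{PSS}), and both properties already fail on $\R^3$; see Section \ref{sec:eg}. So there is no direct real analogue of the concavity argument.

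For $\psi$ with analytic singularities, Question \ref{Q} is answered by resolution of singularities. For general $\psi$ on $\R^n$, Brudnyi's inequality \cite{Br} gives integrability for small exponents. We know of no earlier result at the critical exponent in arbitrary dimension. We answer Question \ref{Q} affirmatively, for all subanalytic sets.

\subsubsection{Formulations}
\

Let $X\subset\C^n=\R^{2n}$ be a bounded set which is subanalytic in $\R^{2n}$, of real dimension $d\ge1$. Let $\mathcal H^d$ be the Hausdorff measure.

\begin{Definition}
A \textbf{weight} on $X$ is a finite product $\prod_j g_j^{a_j}$, where $a_j\in\R$ and the $g_j:X\to(0,+\infty)$ are bounded functions with subanalytic graphs. A \textbf{subanalytic measure} is a finite measure $\mu=h\,\mathcal H^d|_X$, where $h$ is a weight. For a measurable function $\Psi$, put
\[
c_\mu(\Psi):=\sup\Big\{c\ge0:\int_Xe^{-c\Psi}d\mu<+\infty\Big\}.
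\]
\end{Definition}

\subsection{Main result}
\

\begin{Theorem}\label{thm:main}
Let $\mu$ be a subanalytic measure and $g$ a weight on $X$. Let $\varphi$ be psh near $\overline X$, with $\varphi>-\infty$ $\mu$-almost everywhere. Put $\Psi=\varphi-\log g$ and $c=c_\mu(\Psi)$. Then $c>0$. If $c<+\infty$, there is $C>0$ such that
\begin{equation}\label{eq:main}
\mu\{\Psi<-t\}\ge C^{-1}e^{-ct}\qquad\text{for all }t\ge0.
\end{equation}
More precisely, there are a real analytic map $\pi$ from a neighborhood of $0\in\R^d$ to $\overline X$, numbers $\omega_1,\dots,\omega_d\ge0$ and a box $B\subset\R^d$ with the following property. For all large $t$, the set
\[
B_t=\big\{\pi(e^{-\omega_1t}\xi_1,\dots,e^{-\omega_dt}\xi_d):\xi\in B\big\}
\]
satisfies $\mu(B_t)\ge C^{-1}e^{-ct}$, and $\Psi\le-t+C$ $\mu$-almost everywhere on $B_t$.
\end{Theorem}

Nothing is assumed on the singularities of $\varphi$ or on the position of $X$ relative to the complex structure. The constant $C$ is not effective.

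\subsection{Applications}

\subsubsection{Strong openness for subanalytic measures}

\begin{Corollary}\label{c:open}
In the setting of Theorem \ref{thm:main}, if $e^{-\Psi}\in L^1(\mu)$, then $e^{-(1+\eps)\Psi}\in L^1(\mu)$ for some $\eps>0$.
\end{Corollary}

For example, if $\varphi$ is psh near a closed ball $B\subset\R^n\subset\C^n$, then the set of $c>0$ with $\int_Be^{-c\varphi}dx<+\infty$ is open.

\subsubsection{Boundary points}
\

For $o\in\overline X$, let $\mathcal I_X(\varphi)_o$ be the ideal of germs $f\in\mathcal O_{\C^n,o}$ such that $|f|^2e^{-\varphi}$ is $\mathcal H^d$-integrable on $X\cap U$ for some neighborhood $U$ of $o$.

\begin{Corollary}\label{c:bdry}
For every $\varphi$ psh near $o$ there is $\eps>0$ with $\mathcal I_X(\varphi)_o=\mathcal I_X((1+\eps)\varphi)_o$. In particular this holds for $X=D$ and for $X=\partial D$, at every boundary point of a bounded domain $D$ with real analytic boundary.
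\end{Corollary}

Pseudoconvexity is not needed. The statement is false for smoothly bounded convex domains (Section \ref{sec:eg}).

\subsubsection{The Jonsson-Musta\c{t}\u{a} estimate on subanalytic sets}

\begin{Corollary}\label{c:JM}
Let $\psi$ be psh and $F$ holomorphic near $\overline X$, with $\psi>-\infty$ and $F\ne0$ $\mathcal H^d$-almost everywhere on $X$. Suppose that
\[
c:=\sup\Big\{a\ge0:\int_X|F|^2e^{-2a\psi}d\mathcal H^d<+\infty\Big\}<+\infty.
\]
Then $r^{-2}\,\mathcal H^d\big(X\cap\{c\psi-\log|F|<\log r\}\big)$ has a positive lower bound for $r\in(0,1]$.
\end{Corollary}

When $X$ is a ball of $\C^n$, these corollaries give back strong openness and \eqref{eq:JM}. Neither of the two is used in our proof.

\subsubsection{The method}
\

The idea of deriving a volume estimate from a quasi-monomial valuation that computes the exponent is due to Favre-Jonsson \cite{FJ05} and Jonsson-Musta\c{t}\u{a} \cite{JM12,JM13}. Xu \cite{Xu} constructed such valuations for log canonical thresholds of graded sequences of ideals; see \cite{BGMY} for a recent discussion of the problem with an auxiliary ideal. These valuations are complex, and need not be visible on $X$.

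We work instead with infinitesimal real points, in the spirit of Robinson's asymptotic fields \cite{LR}. The log discrepancy is replaced by a measure-theoretic quantity, a variant of Hrushovski's coarse dimension \cite{Hr}. A point realizing the critical exponent is \emph{stable}, and Theorem \ref{thm:stable} says that stable points are monomial. We prove this by projecting away one variable, as in Jung's method. There are two main steps. Stability passes to the base, because Bergman kernels of the fibers detect where the Riesz mass clusters (Proposition \ref{p:base}). Over a monomial base the cluster has an analytic center, by $L^2$ extension (Proposition \ref{p:center}).

\section{Preparations}

Lebesgue measure is denoted by $\lambda$. A \emph{psh germ} is a germ at $0\in\C^d$ that is not identically $-\infty$.

\subsection{$L^2$ methods and other tools}
\

We use the following known results.

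\begin{Lemma}[Demailly \cite{Dem92}]\label{l:dem}
Let $\varphi$ be a psh germ. There is a ball around $0$ on which the following holds. For each integer $\kappa\ge1$ there are a finite set $\mathcal F_\kappa$ of nonzero holomorphic functions and a constant $C_\kappa$ such that, for all small $r>0$,
\[
C_\kappa^{-1}e^{\kappa\varphi(z)}\le\max_{f\in\mathcal F_\kappa}|f(z)|\le C_\kappa r^{-d}\sup_{B(z,r)}e^{\kappa\varphi}.
\]
\end{Lemma}

\begin{Lemma}[Ohsawa-Takegoshi \cite{OT,Oh}]\label{l:OT}
Let $W$ be psh on $\C^p\times\C^q$, $q\ge0$, and let $U_0\in\C^p$. Every entire function $F_0$ on $\{U_0\}\times\C^q$ for which the right side below is finite has an entire extension $F$ with
\[
\int\frac{|F|^2e^{-2W}}{(1+|U-U_0|^2)^{p+1}}\,d\lambda\le C_p\int_{U=U_0}|F_0|^2e^{-2W}d\lambda .
\]
\end{Lemma}

\begin{Lemma}[Berndtsson \cite{Bern06}]\label{l:ber}
Let $\chi$ be psh on a pseudoconvex domain in $\C^m\times\C$. Let $K_z$ be the Bergman kernel, on the diagonal, of the fiber over $z$ with weight $e^{-2\chi(z,\cdot)}$. Then $\log K_z(y)$ is psh or identically $-\infty$.
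\end{Lemma}

\begin{Lemma}[Brudnyi \cite{Br}]\label{l:rem}
Let $a\in\R^d$, let $\varphi$ be psh near $\overline B(a,2r)\subset\C^d$, and suppose that $\sup_{B(a,2r)}\varphi-\sup_{B(a,r)}\varphi\le b$. Then, for $s>0$,
\[
\lambda\Big\{x\in\R^d\cap B(a,r):\varphi(x)<\sup_{B(a,r)}\varphi-s\Big\}\le C_dr^de^{-c_ds/b}.
\]
\end{Lemma}

\begin{Lemma}[see \cite{BM}]\label{l:unif}
A compact subanalytic set is the image, under a real analytic map, of a compact real analytic manifold of the same dimension. The number of connected components of the fibers of a real analytic map is bounded on compact subanalytic sets.
\end{Lemma}

\subsection{Infinitesimal points}
\

We work in a nonstandard extension that is saturated for families of cardinality at most $2^{\aleph_0}$. Germs, exponents such as $\sigma,\beta,\eps$, and constants are standard. Fix an infinitesimal $\delta>0$. For $a\in{}^*\C$ put
\[
\val a:=\operatorname{st}\big(\log|a|/\log\delta\big)\in[-\infty,+\infty].
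\]
Thus $\val a=\alpha\in\R$ means $|a|=\delta^{\alpha+o(1)}$. A \emph{point} is an infinitesimal element of ${}^*\R^d$. For a point $x$, a psh germ $\varphi$ and a holomorphic germ $f$, put
\[
v_x(\varphi):=\val e^{\varphi(x)},\qquad v_x(f):=\val f(x).
\]

\begin{Definition}
For points $x\in{}^*\R^d$ and $b\in{}^*\R^m$, the \textbf{thinness} of $x$ over $b$ is
\[
A(x/b):=\sup\{\val\lambda(S_{b,\delta}):x\in S_{b,\delta}\}\in[0,+\infty].
\]
Here $S$ runs over the standard Borel subsets of $\R^d\times\R^m\times\R$, and $S_{b,\delta}$ is the fiber of ${}^*S$ over $(b,\delta)$. If $m=0$ we write $A(x)$.
\end{Definition}

A \emph{chart} is a real analytic germ $\pi:(\R^d,0)\to(\R^d,0)$ whose Jacobian $J_\pi$ is not identically zero. Psh germs pull back under its complexification.

\begin{Lemma}\label{l:A}
\begin{enumerate}
\item An internal Borel set $T$ of points with $\val\lambda(T)\le\alpha$ contains a point $x$ with $A(x/b)\le\alpha$.
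\item $A(x,y)=A(x)+A(y/x)$, and $A(y/x)\le A(y/x,x'')$ for every $x''$. Also $A(x)\ge\sum_i\val x_i$.
\item $A(\pi(u))=A(u)+\val J_\pi(u)$ for every chart $\pi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Finitely many sets $S_{b,\delta}$ with $\val\lambda(S_{b,\delta})>\alpha$ cannot cover $T$. Apply saturation.

(2) The inequality $A(x,y)\ge A(x)+A(y/x)$ is Fubini's theorem. Conversely, let $(x,y)\in S_\delta$ with $\lambda(S_\delta)\le\delta^\gamma$, and let $\beta>A(y/x)$. The fiber of $S_\delta$ over $x$ has measure at least $\delta^\beta$. The set over which the fibers are this large has measure at most $\delta^{\gamma-\beta}$. Hence $A(x)\ge\gamma-\beta$. The other two assertions follow from the definition.

(3) Put $e=\val J_\pi(u)$. If $e<\infty$, apply the change of variables formula on $\{\delta^{e+\eps}\le|J_\pi|\le\delta^{e-\eps}\}$, where $\pi$ has bounded multiplicity by Lemma \ref{l:unif}. If $e=\infty$, the sets $\{|J_\pi|\le\delta^L\}$ and their images show that both sides are infinite.
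\end{proof}

\begin{Lemma}\label{l:approx}
If $A(x)<\infty$, then for every psh germ $\varphi$ the number $v_x(\varphi)$ is finite, and
\[
v_x(\varphi)=\lim_{L\to\infty}\val\sup_{B(x,\delta^L)}e^\varphi=\lim_{\kappa\to\infty}\frac1\kappa\min_{f\in\mathcal F_\kappa}v_x(f).
\]
\end{Lemma}

\begin{proof}
By Lemma \ref{l:rem}, the real set $\{\varphi<-t\}$ has exponentially small measure near $0$. So $v:=v_x(\varphi)<\infty$.

Fix $\eps,L>0$ and put $r=\delta^L$. Let $S$ be the set of real $a$ near $0$ with
\[
(v+1)\log\delta\le\varphi(a)<\sup_{B(a,r)}\varphi+\eps\log\delta.
\]
The supremum of $\varphi$ on a ball is convex in the logarithm of the radius. Hence $\sup_{B(a,4r)}\varphi-\sup_{B(a,2r)}\varphi\le(v+2)/L$ for $a\in S$. By Lemma \ref{l:rem}, $S$ occupies at most a fraction $C\delta^{c_d\eps L/(v+2)}$ of each real ball of radius $r$ centered in $S$. For large $L$ this gives $\val\lambda(S)>A(x)$, so $x\notin S$. This proves the first equality. Lemma \ref{l:dem} then gives $v\ge\kappa^{-1}\min_fv_x(f)\ge v-\eps-dL/\kappa$.
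\end{proof}

\begin{Definition}
Let $x$ be a point with $A(x)<\infty$.
\begin{enumerate}
\item $x$ is \textbf{toric} if $A(x)=\sum_i\val x_i$.
\item $x$ is \textbf{monomial} if it is the image of a toric point under a chart.
\item $x$ is \textbf{stable} if there are psh germs $\varphi_1,\dots,\varphi_k$ and a constant $C$ such that every point $\tilde x$ satisfies
\begin{equation}\label{eq:stable}
A(\tilde x)\ge A(x)-C\max_i|v_{\tilde x}(\varphi_i)-v_x(\varphi_i)|.
\end{equation}
\end{enumerate}
\end{Definition}

Since $A\ge0$, it is enough to check \eqref{eq:stable} when the maximum is below some fixed positive number. The heart of the paper is the following theorem.

\begin{Theorem}\label{thm:stable}
Every stable point is monomial.
\end{Theorem}

We record what toric points look like.

\begin{Lemma}\label{l:toric}
Let $x=(u,w)$ be toric, with $\val u_i=\omega_i>0$ for $1\le i\le p$ and $\val w_j=0$ for all $j$. Put $\hat u_i=\delta^{-\omega_i}u_i$.
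\begin{enumerate}
\item $\val Q(\hat u,w)=0$ for every nonzero polynomial $Q$ in $p$ variables with coefficients in $\C\{w\}$.
\item For a nonzero germ $f=\sum_\alpha f_\alpha(w)u^\alpha$, we have $v_x(f)=\min\{\langle\alpha,\omega\rangle:f_\alpha\ne0\}$.
\item For a psh germ $\varphi$ there are $\rho,C>0$ such that, for all $t\ge0$,
\[
\varphi\le-v_x(\varphi)t+C\quad\text{on }\{|U_i|\le\rho e^{-\omega_it},\ |W_j|\le\rho\}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Clearly $\val Q(\hat u,w)\ge0$. Apply Lemma \ref{l:rem} to the germs $\log|R^{-\deg Q}Q(R\,\cdot,\cdot)|$, $R\ge1$, whose doubling constants are bounded. It shows that the real set $\{|\hat U|\le R,\ |Q|\le s\}$ has measure at most $CR^ps^c$. Suppose that $\val Q(\hat u,w)>\eps>0$. Taking $s=\delta^\eps$ and $R=\delta^{-\eta}$ with $p\eta<c\eps$ gives $A(x)>\sum\omega_i$, a contradiction.

(2) Apply (1) to the terms of lowest weight.

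(3) Fix a small $\rho$ and let $M(t)$ be the supremum of $\varphi$ on the polydisc. By (2) and Lemmas \ref{l:dem} and \ref{l:approx}, $\limsup_{t\to\infty}M(t)/t\le-v_x(\varphi)$. Since $M$ is convex, $M(t)\le M(0)-v_x(\varphi)t$.
\end{proof}

\subsection{Discs in a fiber}
\

Write $x=(x',y)$ with $y\in{}^*\R$. We consider complex discs $D=D(a,r)$ in the fiber over $x'$, with $a$ infinitesimal and $\sigma(D):=\val r\in(0,\infty)$. For a psh germ $\varphi$, put
\[
v_D(\varphi):=\val\sup_De^{\varphi(x',\cdot)},
\]
and let $m_D(\varphi)$ be the standard part of the mass of $\frac1{2\pi}\Delta\varphi(x',\cdot)$ on $D$. We write $v_D(f)$ for $v_D(\log|f|)$.

Suppose that $v_D(\varphi)<\infty$. Convexity in $\log r$ gives the following facts.
\begin{itemize}
\item Along the discs concentric with $D$, $v(\varphi)$ is a finite, concave, nondecreasing function of $\sigma$. Hence two discs that meet and have the same $\sigma$ have the same $v(\varphi)$.
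\item Doubling the radius changes the supremum of $\varphi$ by a finite amount. By Harnack's inequality, the supremum also differs from the mean over the boundary circle by a finite amount. In particular $v_D$ is additive in $\varphi$.
\end{itemize}
For concentric discs $D'\subset D$, Jensen's formula now gives
\begin{equation}\label{eq:jensen}
(\sigma(D')-\sigma(D))\,m_{D'}\le v_{D'}-v_D\le(\sigma(D')-\sigma(D))\,m_D .
\end{equation}

\begin{Lemma}\label{l:generic}
Suppose that $D$ has a real center and that $v_D(\varphi_i)<\infty$ for $1\le i\le k$. Then there is a real $\tilde y\in D$ with $A(\tilde y/x')\le\sigma(D)$ and $v_{(x',\tilde y)}(\varphi_i)=v_D(\varphi_i)$ for all $i$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l:rem}, on half of the real diameter of $D$ every $\varphi_i$ is within a finite amount of its supremum on $D$. Apply Lemma \ref{l:A}(1).
\end{proof}

For the rest of this section assume that $A(x)<\infty$ and $\beta:=A(y/x')>0$. Put $v_\sigma:=v_{D(y,\delta^\sigma)}$.

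\begin{Lemma}\label{l:const}
$v_\sigma(\varphi)=v_x(\varphi)$ for all $\sigma\ge\beta$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l:approx}, $v_\sigma(\varphi)\to v_x(\varphi)$ as $\sigma\to\infty$. If the claim fails, then by \eqref{eq:jensen} some $D(y,\delta^\sigma)$ with $\sigma>\beta$ has mass at least a standard $m>0$. Since $v_x(\varphi)<\infty$, the mass of $\varphi(x',\cdot)$ on a fixed small disc is $O(|\log\delta|)$. So the real centers of discs of radius $\delta^\sigma$ and mass at least $m$ form a set of measure at most $\delta^{\sigma+o(1)}$. This contradicts $A(y/x')<\sigma$.
\end{proof}

Let $s(\varphi)\in[0,\infty)$ be the left derivative of $\sigma\mapsto v_\sigma(\varphi)$ at $\beta$.

\begin{Lemma}\label{l:zeros}
Suppose that $s(\varphi)\ge1$ and $0<\sigma<\beta$. Then there are an integer $\kappa\ge1$ and a nonzero holomorphic germ $f$ with
\[
v_\sigma(f)\le\kappa v_x(\varphi),\qquad v_\beta(f)-v_\sigma(f)\ge\tfrac\kappa2(\beta-\sigma).
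\]
In particular, by \eqref{eq:jensen}, $f(x',\cdot)$ has at least $\kappa/2$ zeros in $D(y,\delta^\sigma)$.
\end{Lemma}

\begin{proof}
Choose $\kappa$ so that $v_x(f)\ge\kappa\big(v_x(\varphi)-\frac12(\beta-\sigma)\big)$ for all $f\in\mathcal F_\kappa$. By Lemma \ref{l:dem} and concavity, some $f\in\mathcal F_\kappa$ has $v_\sigma(f)\le\kappa v_\sigma(\varphi)\le\kappa\big(v_x(\varphi)-(\beta-\sigma)\big)$.
\end{proof}

A \emph{fibered chart for $x$} is a chart $\Pi(u',y_1)=(\pi(u'),z(u')+y_1)$, together with a point $(u',y_1)$ that is mapped to $x$. Fibered charts can be composed. By Lemma \ref{l:A}, $A(y_1/u')=\beta$. The functions $\sigma\mapsto v_\sigma(\varphi)$ are unchanged by pulling back.

\begin{Lemma}\label{l:recenter}
Let $f$ be a nonzero holomorphic germ, and suppose that $f(x',\zeta)=0$ with $\val(\zeta-y)\ge\sigma>0$. Then there is a fibered chart for $x$ with $\val y_1\ge\sigma$.
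\end{Lemma}

\begin{proof}
Let $Z$ be the closure of the set of all $(a,\operatorname{Re}\xi)$, where $(a,\xi)\in\R^{d-1}\times\C$ lies in a small closed ball, $f(a,\xi)=0$ and $f(a,\cdot)\not\equiv0$. It is compact and subanalytic, of dimension at most $d-1$. As $f(x)\ne0$, we have $(x',\operatorname{Re}\zeta)\in{}^*Z$.

Uniformize $Z$ by Lemma \ref{l:unif}. Choose a preimage $u'$ of this point, and coordinates centered at its standard part. We obtain analytic germs $\pi,z$ with $(\pi(u'),z(u'))=(x',\operatorname{Re}\zeta)$. Since $A(x')<\infty$, the image of $\pi$ is not a null set, so $\pi$ is a chart. Put $y_1=y-\operatorname{Re}\zeta$.
\end{proof}

\subsection{Bergman kernels of a fiber}
\

The next lemma is proved in the Appendix. Fix a base point $x'$, a psh germ $\chi$ and two discs $D_2\subset D_1$ centered at $0$, with $\sigma(D_1)<\sigma(D_2)$. Call a disc $D$ \emph{admissible} if its center lies in $D_1$ and $\sigma(D)\ge\sigma(D_1)$. Call it \emph{heavy} if, in addition, $m_D(\chi)>1$. Put
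\[
\Theta:=\sup_{D\text{ admissible}}\big(v_D(\chi)-\sigma(D)\big).
\]
Let $K$ be the value at $0$ of the Bergman kernel of $D_1$ with weight $e^{-2\chi(x',\cdot)}$.

\begin{Lemma}\label{l:bergman}
Suppose that $\chi(x',\cdot)\ge L\log\delta$ for some standard $L$, that $D_2$ is heavy, and that $m_D(\chi)<2$ for every disc $D$ centered at $0$ with $\sigma(D)=\sigma(D_1)$. Then:
\begin{enumerate}
\item any two heavy discs meet, and $\Theta$ is the supremum over heavy discs alone;
\item $\min\big\{\Theta,\ v_{D_1}(\chi)+\sigma(D_2)-2\sigma(D_1)\big\}\le\frac12\val K\le\Theta$.
\end{enumerate}
\end{Lemma}

\section{Proof of Theorem \ref{thm:stable}}

\subsection{Stability passes to the base}

\begin{Proposition}\label{p:base}
Let $x=(x',y)$ be stable, with $\beta=A(y/x')>0$. Then there is a psh germ $\varphi$ with $s(\varphi)\ge1$. Moreover, there is $\sigma^*\in(0,\beta)$ such that, in every fibered chart for $x$ with $\val y_1\ge\sigma^*$, the base point $u'$ is stable.
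\end{Proposition}

\begin{proof}
\emph{Step 1: Normalization.}
Take $\varphi_i$ as in \eqref{eq:stable}. Replacing $\varphi_i(z)$ by $\frac12(\varphi_i(z)+\varphi_i(\bar z))$ changes nothing at real points, so we assume that $\varphi_i(\bar z)=\varphi_i(z)$.

For $0<\sigma<\beta$, Lemma \ref{l:generic} gives a point $(x',\tilde y)$ of thinness at most $A(x)-(\beta-\sigma)$ at which the values are $v_\sigma(\varphi_i)$. By \eqref{eq:stable},
\[
\beta-\sigma\le C\max_i\big(v_\beta(\varphi_i)-v_\sigma(\varphi_i)\big).
\]
Hence $\varphi_0=\sum_i\varphi_i$ has $s(\varphi_0)>0$. The family formed by $\varphi_0$ and the $\varphi_0+\varphi_i$ also satisfies \eqref{eq:stable}, with another constant. After rescaling and renaming, we may therefore assume that $s(\varphi_i)=6/5$ for $1\le i\le k$. This proves the first assertion. Put $a_i=v_x(\varphi_i)$.

Choose $\ell\in(0,\beta/2)$ so that the slopes of every $v_\sigma(\varphi_i)$ on $[\beta-2\ell,\beta]$ lie in $[6/5,7/5]$. Put
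\[
\sigma_0=\beta-2\ell,\quad\sigma_1=\beta-\ell,\quad\sigma_2=\beta-\ell/5,\quad\sigma_3=\sigma^*=\beta-\ell/10.
\]
Pass to a fibered chart with $\val y_1\ge\sigma_3$, and rename its point $x=(x',y)$. By Lemma \ref{l:A}(3), inequality \eqref{eq:stable} still holds once $\log|J|$ is added to the family, where $J=J_\pi$ depends only on the base variables. We must show that $x'$ is stable.

\smallskip
\emph{Step 2: A trivial case.}
Suppose that $\val g(x')=0$ for every nonzero real analytic germ $g$, and hence for every nonzero holomorphic germ. Put $b=\val y\le\beta$. Then $v_x(f)=b\cdot\operatorname{ord}_{\{y=0\}}f$ for all holomorphic germs $f$.

By Lemma \ref{l:A}(1), choose $\tilde x'$ with $A(\tilde x')=0$, and $\tilde y\in[\delta^b,2\delta^b]$ with $A(\tilde y/\tilde x')\le b$. The point $\tilde x'$ is toric with all weights zero. So by Lemma \ref{l:toric}(2), the same formula holds for $v_{\tilde x}(f)$. By Lemma \ref{l:approx}, $v_{\tilde x}=v_x$ on psh germs. Stability gives $A(x')+\beta\le b$. Thus $A(x')=0$, and $x'$ is stable.

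From now on we fix a real analytic germ $g$ on the base with $0<\gamma:=\val g(x')<\infty$.

\smallskip
\emph{Step 3: Psh functions on the base.}
Put
\[
\chi_i=\max\Big\{\varphi_i,\frac{a_i}\gamma\log|g|\Big\}\quad(1\le i\le k),\qquad\chi_0=\frac5{4k}\sum_{i=1}^k\chi_i.
\]
Over $x'$ we have $v_\sigma(\chi_i)=v_\sigma(\varphi_i)$ for $i\ge1$. So each $\chi\in\{\chi_0,\dots,\chi_k\}$ has slopes in $[6/5,7/4]$ on $[\sigma_0,\beta]$. It also satisfies $v_D(\chi)\le v_x(\chi)$ for every disc $D$ over $x'$.

For $z'\in\C^{d-1}$ near $0$ with $g(z')\ne0$, let $D_j(z')=D(0,|g(z')|^{\sigma_j/\gamma})$. Let $K_\chi(z')$ be the value at $0$ of the Bergman kernel of $D_1(z')$ with weight $e^{-2\chi(z',\cdot)}$. Consider the functions
\begin{equation}\label{eq:family}
\log|g|,\quad\log|J|,\quad\sup_{D_j(z')}\chi(z',\cdot)\ \ (0\le j\le3),\quad\tfrac12\log K_\chi+\tfrac{\sigma_1}\gamma\log|g|,
\end{equation}
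for all $\chi\in\{\chi_0,\dots,\chi_k\}$. They are psh on $\{g\ne0\}$; for the last one we use Lemma \ref{l:ber}. They are bounded above, the last one by the mean value inequality. So they extend to psh germs. We show that this family makes $x'$ stable.

Let $\eps>0$ be small. Let $\tilde x'$ be a point at which the values $v$ of all the germs \eqref{eq:family} are within $\eps$ of their values at $x'$. Constants in $O(\eps)$ will not depend on $\tilde x'$. Over $\tilde x'$ we have
\[
\sigma(D_j)=\sigma_j+O(\eps),\qquad v_{D_j}(\chi)=v_{\sigma_j}(\chi)+O(\eps),
\]
because $\val y\ge\sigma_3$. Apply \eqref{eq:jensen} between $D_0$ and $D_1$, and between $D_2$ and $D_3$. It shows that the hypotheses of Lemma \ref{l:bergman} hold for each $\chi$, over $\tilde x'$ and over $x'$. Denote the two suprema by $\tilde\Theta$ and $\Theta$.

Over $x'$, the discs $D(y,\delta^\sigma)$ with $\sigma_1\le\sigma<\beta$ are heavy, and $v_\sigma(\chi)-\sigma$ increases on this interval. A heavy disc $D$ with $\sigma(D)<\beta$ meets $D(y,\delta^{\sigma(D)})$, so $v_D(\chi)=v_{\sigma(D)}(\chi)$. A disc with $\sigma(D)\ge\beta$ has $v_D(\chi)-\sigma(D)\le v_x(\chi)-\beta$. Hence
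\[
\Theta=v_x(\chi)-\beta\le v_{\sigma_1}(\chi)-\sigma_1+\tfrac34\ell=\big(v_{\sigma_1}(\chi)+\sigma_2-2\sigma_1\big)-\tfrac1{20}\ell.
\]
By Lemma \ref{l:bergman}(2), $\frac12\val K_\chi(x')=\Theta$. Therefore $\frac12\val K_\chi(\tilde x')=\Theta+O(\eps)$. For small $\eps$ this is less than the second entry of the minimum in Lemma \ref{l:bergman}(2) over $\tilde x'$. So it equals $\tilde\Theta$. We have proved that, over $\tilde x'$,
\begin{equation}\label{eq:theta}
\sup_{D\text{ admissible}}\big(v_D(\chi_i)-\sigma(D)\big)=v_x(\chi_i)-\beta+O(\eps)\qquad(0\le i\le k).
\end{equation}

\smallskip
\emph{Step 4: A real disc over $\tilde x'$.}
Choose a disc $D$ over $\tilde x'$, heavy for $\chi_0$, that attains the supremum \eqref{eq:theta} for $\chi_0$ within $\eps$. Its complex conjugate is also heavy, by the symmetry of $\chi_0$. The two discs meet, so $D$ meets the real axis. We may thus take its center to be real. Put $\tau=\beta-\sigma(D)$. Then
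\begin{equation}\label{eq:low}
v_D(\chi_0)\ge v_x(\chi_0)-\tau-O(\eps).
\end{equation}

For $i\ge1$, \eqref{eq:theta} gives $v_D(\chi_i)\le a_i-\tau+O(\eps)$. Summing, we get $v_D(\chi_0)\le v_x(\chi_0)-\frac54\tau+O(\eps)$, and so $\tau\le O(\eps)$. On the other hand, the definition of $\chi_i$ gives $v_D(\chi_i)\le a_i+O(\eps)$. Together with \eqref{eq:low}, this yields
\[
|\tau|=O(\eps),\qquad v_D(\chi_i)=a_i+O(\eps)\quad(1\le i\le k).
\]

Let $D'\supset D$ be the concentric disc with $\sigma(D')=\beta-C_1\eps$, where $C_1$ is a large constant. By \eqref{eq:theta},
\[
v_{D'}(\chi_i)\le a_i-C_1\eps+O(\eps)<\frac{a_i}\gamma\val g(\tilde x').
\]
Hence $v_{D'}(\varphi_i)=v_{D'}(\chi_i)$. By \eqref{eq:jensen} and the bound $2$ on the mass, this number is $a_i+O(\eps)$.

Lemma \ref{l:generic} now gives a real $\tilde y$ with $A(\tilde y/\tilde x')\le\beta$ and $v_{(\tilde x',\tilde y)}(\varphi_i)=a_i+O(\eps)$. By the stability of $x$,
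\[
A(\tilde x')+\beta\ge A(\tilde x',\tilde y)\ge A(x')+\beta-O(\eps).
\]
Thus $x'$ is stable.
\end{proof}

\subsection{An exact center over a toric base}

\begin{Proposition}\label{p:center}
Let $x=(x',y)$, where $x'$ is toric, $\val y>0$ and $0<\beta=A(y/x')<\infty$. Suppose that $s(\varphi)\ge1$ for some psh germ $\varphi$. Then there are a nonzero holomorphic germ $f$ and a zero $\zeta$ of $f(x',\cdot)$ with $\val(\zeta-y)\ge\beta$.
\end{Proposition}

\begin{proof}
Suppose not. Write $x'=(u,w)$, $\omega$ and $\hat u$ as in Lemma \ref{l:toric}. The variable $w$ is frozen throughout the proof.

Let $\K$ be the quotient of $\{a\in{}^*\C:\val a>-\infty\}$ by the ideal $\{\val a=+\infty\}$. It is an algebraically closed valued field. Let $\Bbbk\subset\K$ be the algebraic closure of the field of values at $w$ of meromorphic germs. By Lemma \ref{l:toric}(1), $\val$ is trivial on $\Bbbk$, and the residues of the $\hat u_i$ are algebraically independent over $\Bbbk$.

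For a nonzero $G\in\Bbbk[U,Y]$, with $G(u,Y)=b\prod_j(Y-\zeta_j)$, we have
\[
v_\sigma(G)=\val b+\sum_j\min\{\val(y-\zeta_j),\sigma\}.
\]
After taking a norm and clearing denominators, $G$ divides a nonzero element of $\C\{w\}[U,Y]$. So by our assumption all $\val(y-\zeta_j)$ are less than $\beta$. Hence $v_\sigma(G)=\val G(u,y)$ for $\sigma$ close to $\beta$.

\smallskip
\emph{Step 1: A finite dimensional space.}
Put
\[
L_0=8v_x(\varphi)+(p+1)\sum_i\omega_i+1,\qquad\eps_0=\min\{\omega_1,\dots,\omega_p,\val y,\beta/2\},
\]
and fix an integer $L>L_0/\eps_0$. The space of polynomials in $\Bbbk[U,Y]$ of degree less than $L$ has a basis $G_1,\dots,G_m$ adapted to the valuation. This means that, with $e_a=\val G_a(u,y)$ and $b_a\in\Bbbk$,
\[
\val\sum_ab_aG_a(u,y)=\min\{e_a:b_a\ne0\}.
\]
Choose $\beta/2<\sigma^+<\sigma<\beta$ with $v_{\sigma^+}(G_a)=e_a$ for all $a$. Then $v_{\sigma^+}$ and $v_\sigma$ agree with the valuation at $(u,y)$ on the whole space.

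Take $\kappa$ and $f$ from Lemma \ref{l:zeros} for this $\sigma$. Truncating the Taylor series of $f$ in $(U,Y)$ at a high order, we may assume that $f\in\Bbbk[U,Y]$. Let $N\ge\kappa/2$ be the number of zeros $\zeta$ of $f(u,\cdot)$ with $\val(\zeta-y)\ge\sigma$. After a slight increase of $\sigma^+$, no zero has $\val(\zeta-y)=\sigma^+$. Put
\[
r=\delta^{\sigma^+},\qquad y^+=y+r,\qquad\Lambda=|f(u,y^+)|,
\]
so that $\val\Lambda=v_{\sigma^+}(f)$. Define the internal psh function
\[
W=\frac2N\log|f|+\frac2N\log\max\{|f|,\Lambda\}\quad\text{on }\C^p\times\C.
\]
Then $\nu:=\val e^{W(u,y^+)}=\frac4Nv_{\sigma^+}(f)\le8v_x(\varphi)$.

\smallskip
\emph{Step 2: Two extensions.}
Write $f(u,\cdot)=f_{\rm in}f_{\rm out}$, where $f_{\rm in}$ is monic and its zeros are the $N^+\ge N$ zeros with $\val(\zeta-y)>\sigma^+$. Separating the cases $|Y-y|\ge r/2$ and $|Y-y|\le r/2$, we find
\[
\max\{|f(u,Y)|,\Lambda\}\ge C^{-1}|f_{\rm out}(Y)|\,(r+|Y-y^+|)^{N^+}.
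\]
The two sides are comparable at $Y=y^+$. As $2N^+/N\ge2$, there is a subharmonic function $W_1$ such that
\[
W(u,Y)\ge W_1(Y)+2\log\big(1+|Y-y^+|/r\big),\qquad W(u,y^+)\le W_1(y^+)+C.
\]
Apply Lemma \ref{l:OT} to $W_1$, in the variable $(Y-y^+)/r$. We get an entire function $F_0$ with $F_0(y^+)=1$ and
\[
\int_\C|F_0|^2e^{-2W(u,\cdot)}d\lambda\le\delta^{2\sigma^+-2\nu+o(1)}.
\]
Apply Lemma \ref{l:OT} again, now to $W$ and in the variables $\hat U_i=\delta^{-\omega_i}U_i$. We get an entire extension $F$ of $F_0$ with
\begin{equation}\label{eq:F}
\int\frac{|F|^2e^{-2W}}{(1+|\hat U-\hat u|^2)^{p+1}}\,d\lambda(\hat U)\,d\lambda(Y)\le\delta^{2\sigma^+-2\nu+o(1)}.
\end{equation}

The coefficients of $f$ have valuation zero, so $e^W\le\delta^{o(1)}$ on the unit polydisc in $(U,Y)$. Therefore \eqref{eq:F} gives $|F|\le\delta^{-L_0}$ on the polydisc of radius $1/2$. Let $P=\sum_ac_aG_a$, with $c_a\in\K$, be the Taylor polynomial of $F$ of degree less than $L$. By the choice of $L$,
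\begin{equation}\label{eq:taylor}
\val(F-P)>0\quad\text{wherever all coordinates have valuation at least }\eps_0.
\end{equation}

\smallskip
\emph{Step 3: $F$ is small at a generic point.}
Let $\Bbbk_1$ be the subfield of the residue field generated over $\Bbbk$ by the residues of $\delta^{-\val c_a}c_a$, for $c_a\ne0$. By \eqref{eq:F}, for at least half of the $\hat U$ in the complex unit polydisc,
\begin{equation}\label{eq:fiber}
\int_\C|F|^2e^{-2W}d\lambda(Y)\le\delta^{2\sigma^+-2\nu+o(1)}.
\end{equation}
By saturation, we can choose such a point $\hat u^\sharp$, and a number $\xi$ with $|\xi|\le1$, so that the residues of $\hat u^\sharp_1,\dots,\hat u^\sharp_p,\xi$ are algebraically independent over $\Bbbk_1$. Put $u_i^\sharp=\delta^{\omega_i}\hat u_i^\sharp$.

The map $u\mapsto u^\sharp$ is an isomorphism of valued fields $\Bbbk(u)\to\Bbbk(u^\sharp)$. Extend it to an isomorphism $\iota$ of their valued algebraic closures in $\K$. Choose a zero $\zeta$ of $f(u,\cdot)$ with $\val(\zeta-y)\ge\sigma$, and put
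\[
y^\sharp=\iota(\zeta)+\delta^\sigma\xi,\qquad x^\sharp=(u^\sharp,y^\sharp).
\]
For every $G\in\Bbbk[U,Y]$, both $|G(x^\sharp)|$ and the supremum of $|G(u^\sharp,\cdot)|$ on $D(y^\sharp,\delta^\sigma)$ have valuation $v_\sigma(G)$. Since $v_\sigma(f)-v_{\sigma^+}(f)\ge N(\sigma-\sigma^+)$, the supremum of $e^W$ on this disc has valuation at least $\nu+2(\sigma-\sigma^+)$. The mean value inequality and \eqref{eq:fiber} give
\[
\val F(x^\sharp)\ge-\sigma+\nu+2(\sigma-\sigma^+)+\sigma^+-\nu=\sigma-\sigma^+>0.
\]
By \eqref{eq:taylor}, $\val P(x^\sharp)>0$.

\smallskip
\emph{Step 4: The contradiction.}
We claim that the residues $\gamma_a$ of $\delta^{-e_a}G_a(x^\sharp)$ are linearly independent over $\Bbbk_1$.

Let $R$ be the associated graded ring of the valued field $\Bbbk(u^\sharp)^{\rm alg}(\delta^\sigma\xi)$. It is a domain, algebraic over the polynomial subring generated over $\Bbbk$ by the classes of the $u_i^\sharp$ and of $\delta^\sigma\xi$. Sending the class of an element $b$ to the residue of $\delta^{-\val b}b$ defines a ring homomorphism from $R$ to the residue field of $\K$. It is injective on that subring, and hence on $R$. The classes of the $G_a(x^\sharp)$ are linearly independent over $\Bbbk$, because the basis is adapted to $v_\sigma$. So the $\gamma_a$ are linearly independent over $\Bbbk$.

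The $\gamma_a$ are algebraic over the field generated over $\Bbbk$ by the residues of $\hat u^\sharp$ and $\xi$. Thus $\Bbbk(\gamma_1,\dots,\gamma_m)$ and $\Bbbk_1$ are free over $\Bbbk$. As $\Bbbk$ is algebraically closed, they are linearly disjoint. This proves the claim.

It follows that $\min_a(\val c_a+e_a)=\val P(x^\sharp)>0$. Since $\val G_a(u,y^+)\ge v_{\sigma^+}(G_a)=e_a$, we get $\val P(u,y^+)>0$. By \eqref{eq:taylor}, this contradicts $F(u,y^+)=1$.
\end{proof}

\subsection{The induction}
\

We prove Theorem \ref{thm:stable} by induction on $d$, the case $d=0$ being trivial. Let $x$ be stable. If $A(x)=0$, then $x$ is toric. Otherwise, Lemma \ref{l:A}(2) shows that some coordinate has positive thinness over the others. So we may write $x=(x',y)$ with $\beta=A(y/x')>0$.

Take $\varphi$ and $\sigma^*$ from Proposition \ref{p:base}. By Lemmas \ref{l:zeros} and \ref{l:recenter}, there is a fibered chart with $\val y_1\ge\sigma^*$. Its base point is stable, hence monomial by induction. After composing with a chart of the base, we may assume that the base point is toric.

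Proposition \ref{p:center} and Lemma \ref{l:recenter} now give a further fibered chart, with point $(u',y_2)$ and $\val y_2\ge\beta$. As $\val y_2\le A(y_2/u')=\beta$, equality holds. By Proposition \ref{p:base} and induction once more, we may assume that $u'$ is toric. Then
\[
A(u',y_2)=\sum_i\val u_i'+\val y_2,
\]
so $(u',y_2)$ is toric and $x$ is monomial. \qed

\section{Proofs of Theorem \ref{thm:main} and the corollaries}

\subsection{Proof of Theorem \ref{thm:main}}
\

\emph{Step 1: Reduction to a manifold.}
Let $g_1,\dots,g_m$ be the subanalytic functions that occur in $h$ and $g$. Uniformize the closure of the graph of $(g_1,\dots,g_m)$ by Lemma \ref{l:unif}. Discard the components on which the induced map to $\C^n$ has generic rank less than $d$; their images are $\mathcal H^d$-null.

We obtain a compact real analytic $d$-manifold $M$ and an analytic map $M\to\overline X$. The $g_j$ become analytic on $M$, and the multiplicity of the map is bounded and at least $1$ almost everywhere on $X$. By the area formula, $\mu$ is comparable to the image of a finite measure on $M$.

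So we may work on $M$. In local coordinates, $d\mu=h\,d\lambda$, and $h$ and $g$ are products of real powers of moduli of nonzero analytic functions. The function $\varphi$ is the restriction of a psh germ, obtained by complexifying the map.

By resolution of singularities, the integrable function $h$ lies in $L^q_{\rm loc}$ for some $q>1$. Hence, locally,
\begin{equation}\label{eq:holder}
\mu(S)\le C\lambda(S)^\theta\quad\text{for some }\theta>0.
\end{equation}
By Lemma \ref{l:rem}, $\lambda\{\Psi<-t\}$ decays exponentially. So $c>0$. Assume from now on that $c<+\infty$.

\smallskip
\emph{Step 2: A stable point.}
Since $e^{-c'\Psi}\notin L^1(\mu)$ for $c'>c$, there is an infinitesimal $\delta>0$ such that $T=\{\Psi<\log\delta\}$ has $\val\mu(T)\le c$. By saturation, choose $x\in T$ outside all fibers $S_\delta$ of standard Borel sets with $\val\mu(S_\delta)>c$. Take coordinates centered at the standard part of $x$. Write $v_x(h)=\val h(x)$ and $v_x(\Psi)=\val e^{\Psi(x)}$.

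By \eqref{eq:holder}, $A(x)<\infty$. So $v_x(h)$ and $v_x(\Psi)$ are finite. Intersecting sets that contain $x$ with $\{h\le\delta^{v_x(h)-\eps}\}$, we see that
\[
A(x)+v_x(h)\le c,\qquad v_x(\Psi)\ge1.
\]

Let $\tilde x$ be any point with $A(\tilde x)<\infty$, and let $0<c'<c$. Chebyshev's inequality for the integrable function $he^{-c'\Psi}$ gives $A(\tilde x)\ge c'v_{\tilde x}(\Psi)-v_{\tilde x}(h)$. Hence
\[
A(\tilde x)+v_{\tilde x}(h)\ge c\,v_{\tilde x}(\Psi).
\]
Taking $\tilde x=x$, we find
\begin{equation}\label{eq:equal}
A(x)+v_x(h)=c,\qquad v_x(\Psi)=1.
\end{equation}
Subtracting, we get
\[
A(\tilde x)-A(x)\ge c\big(v_{\tilde x}(\Psi)-v_x(\Psi)\big)-\big(v_{\tilde x}(h)-v_x(h)\big).
\]
Both $\Psi$ and $\log h$ are real linear combinations of psh germs. So $x$ is stable.

\smallskip
\emph{Step 3: The boxes.}
By Theorem \ref{thm:stable}, $x=\pi(u)$ for a chart $\pi$ and a toric point $u$. Put $\omega_i=\val u_i\ge0$ and $E_t\xi=(e^{-\omega_it}\xi_i)_i$. By Lemma \ref{l:toric}(3),
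\[
\varphi(\pi(E_t\xi))\le-v_x(\varphi)t+C\qquad\text{for }|\xi_i|\le\rho,\ t\ge0.
\]
Let $G$ be a nonzero analytic germ. By Lemma \ref{l:toric}(2), $e^{v_u(G)t}G(E_t\xi)$ converges uniformly near $0$, as $t\to\infty$, to a nonzero analytic function of $\xi$. Apply this to $J_\pi$ and to the pullbacks of the factors of $h$ and $g$. Choose a small closed real box $B\subset\{|\xi_i|<\rho\}$ on which none of these finitely many limits vanishes.

For $\xi\in B$ and large $t$, we obtain from \eqref{eq:equal} that $\Psi(\pi(E_t\xi))\le-t+C$. Since $\pi$ has bounded multiplicity where $J_\pi\ne0$,
\[
\mu(\pi(E_tB))\ge C^{-1}\exp\Big(-t\Big(\sum_i\omega_i+v_u(J_\pi)+v_x(h)\Big)\Big)=C^{-1}e^{-ct}.
\]
The last equality follows from Lemma \ref{l:A}(3) and \eqref{eq:equal}. Composing $\pi$ with the map $M\to\overline X$ gives the sets $B_t$. Shifting $t$ by a constant gives \eqref{eq:main}. \qed

\subsection{Proofs of the corollaries}
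\

\emph{Corollary \ref{c:open}.} We have $c_\mu(\Psi)\ge1$. If equality held, \eqref{eq:main} would give
\[
\int_Xe^{-\Psi}d\mu\ge\int_0^\infty e^t\mu\{\Psi<-t\}\,dt=+\infty.
\]

\emph{Corollary \ref{c:bdry}.} Let $f\in\mathcal I_X(\varphi)_o$, and let $U$ be a small ball around $o$. If $X\cap U\cap\{f\ne0\}$ has dimension less than $d$, there is nothing to prove for $f$. Otherwise, apply Corollary \ref{c:open} on this set, with $h=|f|^2$ and $\Psi=\varphi$. The ideal is finitely generated, so one $\eps$ works for all $f$.

\emph{Corollary \ref{c:JM}.} Let $\mu$ be $\mathcal H^d$ on $X\cap\{F\ne0\}$, and let $\Psi=2c\psi-\log|F|^2$. We claim that $c_\mu(\Psi)\le1$; the argument is the one used in \cite{BGY} for a ball. Suppose that $e^{-a\Psi}\in L^1(\mu)$ with $a>1$. Small negative powers of $|F|$ are $\mu$-integrable. By H\"older's inequality,
\[
|F|^2e^{-2a'c\psi}=e^{-a'\Psi}|F|^{2-2a'}
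\]
is then integrable for $a'>1$ close to $1$. Since $c>0$ by Theorem \ref{thm:main}, this contradicts the definition of $c$. Now take $t=-2\log r$ in \eqref{eq:main}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{l:bergman}}
\

Write $\sigma_j=\sigma(D_j)$, and omit $\chi$ from $v_D$ and $m_D$. Put $b=v_{D_1}-\sigma_1$.

(1) Any two admissible discs lie in a common disc centered at $0$ with $\sigma=\sigma_1$. Its mass is less than $2$, so two heavy discs must meet. Now enlarge an admissible disc concentrically. By \eqref{eq:jensen}, $v_D-\sigma(D)$ does not decrease as long as the disc is not heavy. The disc is heavy once its radius is twice that of $D_1$, since it then contains $D_2$. The assertion follows by continuity in $\sigma$.

(2) \emph{The first inequality.} Let $F$ be holomorphic on $D_1$, with $\int_{D_1}|F|^2e^{-2\chi}d\lambda\le1$. If $D\subset D_1$ is a disc with center $a$, the mean value inequality gives
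\[
\val F(a)\ge v_D-\sigma(D).
\]
Likewise $\val F'\ge b-\sigma_1$ on $\frac12D_1$.

Let $D$ be heavy, so that it meets $D_2$. If $\sigma(D)\le\sigma_2$, then $v_D$ equals $v$ of a disc centered at $0$, contained in $D_1$, with the same $\sigma$. In this case $\val F(0)\ge v_D-\sigma(D)$. If $\sigma(D)>\sigma_2$, then $D\subset D_1$ and its center $a$ has $\val a\ge\sigma_2$. In this case
\[
\val F(0)\ge\min\{v_D-\sigma(D),\ b+\sigma_2-\sigma_1\}.
\]
Take for $F$ the extremal function, for which $|F(0)|^2=K$, and use (1).

\emph{The second inequality.} We have $K^{-1}\le\int_{D_1}e^{-2\chi}d\lambda$. Fix a standard $\eta>0$. For $a\in D_1$, let $\sigma(a)$ be the least element $\sigma$ of $\{\sigma_1,\sigma_1+\eta,\sigma_1+2\eta,\dots\}$ such that the Riesz mass of $D(a,\delta^\sigma)$ is at most $1/2$. The lower bound on $\chi$ and \eqref{eq:jensen} show that $\sigma(a)$ takes only finitely many values.

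Let $D=D(a,\delta^{\sigma(a)})$. On $D$, write $\chi$ as a harmonic function plus a Green potential of mass at most $1/2$. On the concentric disc $\frac12D$, the harmonic part is within a finite amount of $\sup_D\chi$, by Harnack's inequality. Jensen's inequality applied to the potential gives
\[
\int_{\frac12D}e^{-2\chi}d\lambda\le C\delta^{2\sigma(a)}e^{-2\sup_D\chi}\le\delta^{-2\Theta+o(1)}.
\]

For a fixed $\sigma>\sigma_1$, each $a$ with $\sigma(a)=\sigma$ is the center of a disc of radius $\delta^{\sigma-\eta}$ and mass greater than $1/2$. At most three such discs are pairwise disjoint. So these points are covered by $O(\delta^{-2\eta})$ of the discs $\frac12D$. The points with $\sigma(a)=\sigma_1$ are covered by $\delta^{o(1)}$ of them. Therefore $K^{-1}\le\delta^{-2\Theta-2\eta+o(1)}$. Letting $\eta\to0$ completes the proof. \qed

\subsection{Two examples}\label{sec:eg}
\

\emph{Smoothness is not enough.} This is the familiar effect of flat functions on integrability exponents. Let $D\subset\C^2$ be a bounded smooth convex domain given near $0$ by $\operatorname{Re}z_1>e^{-1/|z_2|}$, and let $\varphi=\log|z_1|^2$. Let $U$ be a small neighborhood of $0$. Integrating first in $z_1$, we find
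\[
\int_{D\cap U}e^{-\varphi}d\lambda\le C\int_{|z_2|<1}\frac{d\lambda}{|z_2|}<+\infty.
\]
For every $\eps>0$, however,
\[
\int_{D\cap U}e^{-(1+\eps)\varphi}d\lambda\ge C^{-1}\int_{|z_2|<\rho}e^{2\eps/|z_2|}d\lambda=+\infty,
\]
where $\rho>0$ is small. So Corollary \ref{c:bdry} fails for $D$.

\emph{There is no effective version.} Let $\mu$ be Lebesgue measure on the unit ball of $\R^3$. For $j\ge2$, put
\[
\varphi_j=\Big(1-\frac1j\Big)\log\big|z_1^2+z_2^2+z_3^2-j^{-2}\big|.
\]
These psh functions converge in $L^1_{\rm loc}(\C^3)$ to $\varphi=\log|z_1^2+z_2^2+z_3^2|$, and $c_\mu(\varphi)=3/2$. On the other hand, $c_\mu(\varphi_j)=j/(j-1)\to1$.

The integrals $\int e^{-\varphi_j}d\mu$ are bounded. Indeed, the region $|x|\le2/j$ contributes $O(j\cdot j^{-1-2/j})=O(1)$, and the rest contributes at most $C\int_{|x|<1}|x|^{-2}dx$. Thus the exponent is not lower semicontinuous on $\R^3$. Moreover, the number $\eps$ in Corollary \ref{c:open} cannot be bounded below in terms of $\sup\varphi$ and $\int e^{-\varphi}d\mu$.

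\end{document}
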